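\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Imp}{Imp}

\begin{document}

\title[Jordan boundaries of immediate basins]{Jordan boundaries of immediate basins,\\ with an application to McMullen maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic function on a simply connected plane domain. We prove that every attracting or parabolic immediate basin of $f$ that is compactly contained in this domain is bounded by a Jordan curve. Nothing is assumed about the critical orbits. This extends the Roesch--Yin theorem from polynomials to all entire functions, and it characterizes the immediate basins of rational maps that are Jordan domains. For the McMullen maps $z^m+\lambda/z^\ell$ with arbitrary $m,\ell\geq2$, we deduce that the immediate basin of infinity is a Jordan domain unless the Julia set is a Cantor set. Its boundary is then a quasi-circle if and only if it carries no parabolic point and no recurrent critical point.
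\end{abstract}

\maketitle

\section{Introduction}

One of the basic questions about a Fatou component is whether its boundary is a Jordan curve. When the critical orbits are under control, expansion gives the answer; see \cite{Mo}, \cite{Pi} for subhyperbolic rational maps and \cite{ARS}, \cite{BFR} for hyperbolic and strongly geometrically finite entire functions. Without such control, the main result is due to Roesch and Yin \cite{RY}: bounded attracting and parabolic components of polynomials are Jordan domains. Their proof needs a Yoccoz puzzle. Beyond polynomials, puzzles for this purpose have been built one family at a time, for instance for Newton maps \cite{R}, \cite{WYZ} and for cosine maps with bounded postcritical set \cite{QW}.

Another such family consists of the McMullen maps
$$f_\lambda(z)=z^m+\lambda/z^\ell,\qquad \lambda\in\C^*,\quad m,\ell\geq2 .$$
Write $B_\lambda$ for the immediate basin of $\infty$. For $m=\ell\geq3$, Qiu, Wang and Yin \cite{QWY} answered a question of Devaney by proving that $\partial B_\lambda$ is a Jordan curve unless the Julia set is a Cantor set. Their puzzle degenerates when $m=\ell=2$. Gao, Yang and Zeng \cite{GYZ} recently settled that case for postcritically finite parameters. We treat all parameters, and the exponents need not be equal.

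\begin{thm}\label{A}
Let $m,\ell\geq2$ and $\lambda\in\C^*$. Then either $J(f_\lambda)$ is a Cantor set or $\partial B_\lambda$ is a Jordan curve.
\end{thm}

It was left open in \cite{QWY} whether this curve can be a quasi-circle when it passes through a recurrent critical point. It cannot, and so the sufficient condition given there for $m=\ell\geq 3$ is also necessary.

\begin{thm}\label{B}
Let $m,\ell\geq2$, and assume that $J(f_\lambda)$ is not a Cantor set. Then $\partial B_\lambda$ is a quasi-circle if and only if no parabolic periodic point and no recurrent critical point lies on it.
\end{thm}

Theorem \ref{A} comes from a local statement, which is our main result. Let $f:\Omega\to\C$ be a non-constant holomorphic function on a plane domain. Let $\Pi$ be a small disk about an attracting fixed point, or an attracting petal at a parabolic fixed point of multiplier $1$. The component of $\bigcup_{n\geq0}f^{-n}(\Pi)$ containing $\Pi$ is called an \emph{immediate basin}.

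\begin{thm}\label{C}
Let $\Omega\subset\C$ be a simply connected domain and let $f:\Omega\to\C$ be holomorphic. If an attracting or parabolic immediate basin $B$ is compactly contained in $\Omega$, then $\partial B$ is a Jordan curve.
\end{thm}

The corresponding statement for Siegel disks is false, by an example of Ch\'eritat \cite{Ch}. For globally defined maps, Theorem \ref{C} gives:

\begin{thm}\label{D}
1. Every bounded periodic attracting or parabolic Fatou component of an entire function is a Jordan domain.

2. Let $B$ be an invariant attracting or parabolic Fatou component of a rational map of degree at least two. Then $B$ is a Jordan domain if and only if some component of $\overline{\C}\setminus\overline B$ contains a point together with all its preimages.
\end{thm}

For polynomials, part 1 is the Roesch--Yin theorem, which we do not use. Part 2 removes the hypothesis of subhyperbolicity from a criterion of Morosawa \cite{Mo}. We do not settle the maps $z^m+\lambda/z$ with a simple pole: our verification of the criterion in Section 6 requires $\ell\geq2$.

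In the setting of Theorem \ref{C} there are no external rays, and the pullback of a small disk along $\partial B$ may leave $\Omega$. We replace the rays by a length--area argument, and we cut the pullbacks off at a fixed distance from $\partial B$. The loss caused by cutting is controlled as long as successive pullbacks overlap boundedly. In the most recurrent case we play the Gr\"otzsch inequality against the Kahn--Lyubich Covering Lemma \cite{KL}. That strategy comes from \cite{KS}, \cite{QY}, and is also used in \cite{RY} and in Zeng's recent work on wandering Julia components \cite{Z}. Those papers rely on the enhanced nest of \cite{KSS}. We use a simpler nest, made of longest first-entry pullbacks, which has bounded overlap.

Here is the plan.

Section 2 collects facts about the basin and about extremal width.

Section 3 shows that the prime end impressions of $B$ are pairwise disjoint.

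Section 4 studies pullbacks with bounded overlap.

Section 5 shows that the impressions are points, and proves Theorems \ref{C} and \ref{D}.

Sections 6 and 7 prove Theorems \ref{A} and \ref{B}, respectively.

\section{Preliminaries and Notations}

In Sections 2--5, $f$, $\Omega$ and $B$ are as in Theorem \ref{C}. Standard facts on iteration and on prime ends can be found in \cite{Mi} and \cite{Po}. A compact plane set is \emph{full} if its complement is connected.

\subsection{The basin}

Let $W$ be the unbounded component of $\C\setminus\overline B$, and put
$$K=\C\setminus W,\qquad X=K\setminus B .$$
Then $K$ is a full continuum in $\Omega$, and $f(K)\subset K$ by the maximum principle. By Vitali's theorem, the iterates converge to the fixed point on the whole component of $\operatorname{int}K$ containing $B$, so this component is $B$. Hence $B$ is simply connected and $\partial B\subset\partial W$.

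The map $f:B\to B$ is proper, of some degree $m\geq2$. A Riemann map $\Phi:\D\to B$ conjugates it to a Blaschke product whose Julia set is $\partial\D$. (In the parabolic case this holds because the hyperbolic distance between consecutive points of an orbit tends to zero.) So there is a homeomorphism $\zeta:\Ss=\mathbb R/\mathbb Z\to\partial\D$ conjugating $\tau(t)=mt$ to this Blaschke product.

The \emph{impression} $\Imp(t)$ is the cluster set of $\Phi$ at $\zeta(t)$. The impressions are compact and connected, they depend upper semicontinuously on $t$, their union is $\partial B$, and $f(\Imp(t))\subset\Imp(mt)$.

A holomorphic function on a closed Jordan disk is a polynomial in a suitable conformal coordinate (Lowther, Speyer, Richards; see \cite{Ri}). We need the coordinate to be close to the identity, so we give the argument.

\begin{lem}\label{model}
There are a polynomial $p$ and a $\frac54$-quasiconformal diffeomorphism $\varphi$ of $\C$, equal to the identity near $\infty$, such that $\varphi$ is conformal and $f=p\circ\varphi$ in a neighborhood of $K$.
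\end{lem}

\begin{proof}
Take a Jordan disk $\Delta$ with $K\subset\Delta\Subset\Omega$. Let $q$ be a polynomial whose zeros, with multiplicity, are those of $(f')^2$ in $\overline\Delta$. Let $r$ be a polynomial such that $(f-r)/q$ is holomorphic. Approximate $(f-r)/q$ on $\overline\Delta$ by a polynomial $s$, and set $p=r+qs$. Then $\varepsilon=(p-f)/(f')^2$ is holomorphic on $\overline\Delta$, and as small as we wish.

Write $f(z+y)=f(z)+f'(z)y+y^2R(z,y)$. By the contraction principle, the equation $h+h^2R(z,f'h)=\varepsilon$ has a holomorphic solution on $\Delta$ with $\sup|h|\leq2\sup|\varepsilon|$. It satisfies $f(z+f'(z)h(z))=p(z)$. Fix a smooth function $\chi$, compactly supported in $\Delta$ and equal to $1$ near $K$. For small $\varepsilon$, the map $z+\chi f'h$ is a diffeomorphism $C^1$-close to the identity. Its inverse is the required $\varphi$.
\end{proof}

We write $G=p\circ\varphi$ and $d=\deg p\geq m$. The map $G$ is a branched covering of $\C$, $G^{-1}(W)\subset W$, and $B$ is a component of $G^{-1}(B)$.

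\subsection{Extremal width}

The width $\W(\Gamma)$ of a family of paths is the infimum of $\iint\rho^2$ over the metrics $\rho$ giving every path length at least $1$. It is subadditive. Pulling back metrics shows that
\begin{equation}\label{push}
\W(\Gamma)\leq D\,\W(g(\Gamma))
\end{equation}
if $g$ is holomorphic and at most $D$-to-one on a domain containing the paths.

For $A\Subset U$, let $\W(U,A)$ be the width of the family of paths in $U$ from $\overline A$ to $\partial U$. For Jordan disks it equals $1/\operatorname{mod}(U\setminus\overline A)$. By the Gr\"otzsch inequality, if $U_0\Supset\dots\Supset U_k$ are Jordan disks and each $\W(U_i,U_{i+1})\leq M$, then $\W(U_0,U_k)\leq M/k$.

The following is the Covering Lemma of \cite{KL} with $\eta=1/2$, stated in terms of widths.

\begin{thm}[Kahn--Lyubich]\label{KL}
Let $U\Supset A'\Supset A$ and $V\Supset Y'\Supset Y$ be Jordan disks, and let $Q:(U,A',A)\to(V,Y',Y)$ be a holomorphic branched covering between the respective disks. Suppose $\deg(Q|_U)\leq D$ and $\deg(Q|_{A'})\leq D'$. Then
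$$\W(U,A)\leq\max\big\{C(D),\ \tfrac12\W(Y',Y),\ 4(D')^2\,\W(V,Y)\big\},$$
where $C(D)$ depends only on $D$.
\end{thm}

\section{Cuts in the Dynamical Plane}

The purpose of this section is to assign an angle to every point of $X$.

\begin{pro}\label{theta}
There is a continuous map $\theta:X\to\Ss$ whose fiber $F_t=\theta^{-1}(t)$ is the union of $\Imp(t)$ and the bounded components of $\C\setminus\overline B$ with boundary in $\Imp(t)$. Moreover $f(F_t)\subset F_{mt}$, and $F_I=\bigcup_{t\in I}F_t$ is a full continuum whenever $I$ is a point or a proper closed arc.
\end{pro}

The key is to find a single point accessible from both $B$ and $W$. We use coding trees, as in \cite{Pr}, and count inverse branches by area, as in \cite{L}.

\begin{lem}\label{access}
There are paths $\alpha:[0,1)\to B$ and $\beta:[0,1)\to W$ converging to the same point.
\end{lem}

\begin{proof}
\textbf{Step 1.} \emph{Good paths.} Let $S$ be the countable set of critical values of the iterates of $G$. For $z\notin S$ put
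$$\rho(z)=\sum_{k\geq0}(2/3)^{k}\sum_g\|Dg(z)\|^2,$$
where $g$ runs over the local branches of $G^{-k}$. We have $\|Dg\|^2\leq(5/4)^k\operatorname{Jac}g$, and every large disk centered at $0$ contains its preimage. So $\rho$ is locally integrable.

Call a polygonal path $\gamma$ \emph{good} if it avoids $S$ and $\int_\gamma\rho\,|dz|<\infty$. By the Cauchy--Schwarz inequality, the lifts $\tilde\gamma$ of a good path under $G^k$ satisfy
\begin{equation}\label{lifts}
\sum_{\tilde\gamma}\len(\tilde\gamma)^2\leq C_\gamma(3/2)^k .
\end{equation}
Call $z\notin S$ \emph{regular} if $y\mapsto\rho(y)/|y-z|$ is locally integrable. Almost every point is regular. If $z$ is regular, integration in polar coordinates shows that $[z,y]$ is good for almost every $y$. Hence any two regular points of a domain are joined by a good path in that domain.

\textbf{Step 2.} \emph{Two trees.} Choose $b\in B$ and $b'\in W$ so that they and their $G$-preimages are regular. Join $b$ to $b'$ by a good path $\delta$. Join each point of $G^{-1}(b)\cap B$ to $b$ by a good path in $B$, and each point of $G^{-1}(b')$ to $b'$ by a good path in $W$. A lift under $G^k$ of a path of these last two types is called an \emph{edge of level $k$}.

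Every point of $G^{-k-1}(b')$ is the initial point of exactly one edge of level $k$. This edge lies in $W$ and ends in $G^{-k}(b')$. The same holds in $B$ for the points of $G^{-k-1}(b)\cap B$.

Let $x$ be one of the $m^n$ points of $G^{-n}(b)\cap B$, and let $\delta_x$ be the lift of $\delta$ under $G^n$ starting at $x$. Let $e_{n-1}(x),\dots,e_0(x)$ be the successive edges leading from $x$ to $b$. Let $e'_{n-1}(x),\dots,e'_0(x)$ be those leading from the endpoint of $\delta_x$ to $b'$.

Fix $k<n$. The image under $G^k$ of the path $\delta_x\,e'_{n-1}(x)\cdots e'_k(x)$ depends only on $G^k(x)$, and it avoids the critical values of $G^k$. By uniqueness of path lifting, the $m^k$ points $x$ with a given image $G^k(x)$ produce $m^k$ \emph{different} lifts $e'_k(x)$ of one good path. By \eqref{lifts}, the average over all $x$ of $\len(e'_k(x))^2$ is therefore at most
$$C(3/2)^km^{-k}\leq C(3/4)^k.$$
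The same bound holds for $e_k(x)$, and for $\delta_x$ with $k=n$.

\textbf{Step 3.} \emph{The limit.} Since $\frac65\cdot\frac34<1$, for each $n$ there is a point $x_n$ with
$$(6/5)^n\len(\delta_{x_n})^2+\sum_{k<n}(6/5)^k\big(\len(e_k(x_n))^2+\len(e'_k(x_n))^2\big)\leq C',$$
where $C'$ does not depend on $n$. There are finitely many edges of each level. So along a subsequence, $e_k(x_n)$ and $e'_k(x_n)$ are eventually equal to fixed edges $e_k$ and $e'_k$, for every $k$. Traversed backwards, the $e_k$ form a path of finite length in $B$, and the $e'_k$ form one in $W$. The initial points of $e_k$ and $e'_k$ are at distance $O((5/6)^{k/2})$, so the two paths have the same limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{theta}]
Call $a\in\Ss$ a \emph{cut angle} if there are paths $\alpha,\beta$ as in Lemma \ref{access} with $\Phi^{-1}\circ\alpha\to\zeta(a)$. Their common limit is then the radial limit $z_a$ of $\Phi$ at $\zeta(a)$. By the lemma, a cut angle exists. If $ma$ is a cut angle, so is $a$: lift $\alpha$ to the path in $B$ with angle $a$, and lift $\beta$ under $G$ from the landing point of that path. Thus cut angles are dense.

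Different cut angles have different points $z_a$. Otherwise the images of two radii would form a Jordan curve in $K$. Its interior would lie in $\operatorname{int}K$, hence in $B$. Then $\Phi$ would have constant radial limits on an arc, which is impossible.

Now let $s\neq t$, $z\in\Imp(s)$ and $z'\in\Imp(t)$. Choose cut angles $a,a'$ separating $s$ from $t$, with $z_a,z_{a'}\notin\{z,z'\}$. The images of the two radii, together with a path through $W$ from $z_a$ to $z_{a'}$, form a closed curve $\Gamma$ with $\Gamma\cap X=\{z_a,z_{a'}\}$. The winding numbers of $\Gamma$ on the two components of $B\setminus\Gamma$ differ by one. So $z$ and $z'$ lie in different components of $\C\setminus\Gamma$. In particular $z\neq z'$, and these points are not both on the boundary of one bounded component $H$ of $\C\setminus\overline B$.

Hence the sets $F_t$ form a partition of $X$, which defines $\theta$. It is continuous on $\partial B$, by upper semicontinuity of the impressions. If $y\in H$ and $z\in\partial B$, the segment $[y,z]$ contains a point of $\partial H\subset\partial B$, and this point has the same angle as $y$. So $\theta$ is continuous on $X$.

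The fibers are connected, so $F_I$ is a continuum. Its complement $B\cup W\cup\bigcup_{t\notin I}F_t$ is connected, because each fiber meets $\partial B\subset\partial W$. Finally, $f(\Imp(t))\subset F_{mt}$ and $F_{mt}$ is full, so $f(F_t)\subset F_{mt}$ by the maximum principle.
\end{proof}

We next extend the angle to a neighborhood of $X$. The symbols $F_t$ and $F_I$ will continue to denote subsets of $X$.

\begin{lem}\label{N}
There are an open annulus $N$ with $X\subset N\Subset\Omega$ and a continuous extension of $\theta$ to $N\cup f(N)$ such that:

1. On $N$, the map $\varphi$ is conformal, $f=G$, and $\theta\circ f=m\theta$.

2. If $U\subset N$ is a simply connected domain, then so is each component of $N\cap f^{-1}(U)$.
\end{lem}

\begin{proof}
Let $\theta_0$ be any continuous extension of $\theta$ to a neighborhood of $X$. There is a bounded continuous function $e:\C\to\mathbb R$, vanishing on $X$, with $\theta_0\circ f-m\theta_0=e \pmod 1$ near $X$. The usual series
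$$\theta=\theta_0+\sum_{j\geq0}m^{-j-1}\,e\circ G^j$$
defines another extension, and it satisfies $\theta\circ f=m\theta$ near $X$.

Let $N=\Delta\setminus\Phi(r\overline\D)$, where $\Delta$ is a small Jordan neighborhood of $K$ and $r$ is close to $1$. Then 1 holds, and $f(\Phi(0))\notin N$. If a Jordan curve lies in $N\cap f^{-1}(U)$, its interior is mapped into $U$, by the argument principle. So this interior omits $\Phi(0)$, and therefore lies in $N$. This proves 2.
\end{proof}

\section{Pullbacks with Bounded Overlap}

Our pullbacks will be cut off, so the maps between them will not be proper. We first complete them to proper maps. A finite sequence of sets has \emph{overlap at most $q$} if no point belongs to more than $q$ of its terms. Put $D(q)=d^{dq}$.

\begin{lem}\label{complete}
Let $U_0,\dots,U_n\subset N$ be simply connected domains with $f(U_l)\subset U_{l+1}$ and overlap at most $q$.

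1. There are a univalent map $\iota:U_0\to\D$ and a proper holomorphic map $Q:\D\to U_n$ of degree at most $D(q)$ such that $Q\circ\iota=f^n$. In particular, $f^l$ is at most $D(q)$-to-one on $U_0$ for $l\leq n$.

2. Let $Y\subset U_n$ be a simply connected domain. If the sets $U_l\cap f^{-(n-l)}(Y)$ have overlap at most $q'$, then $Q$ has degree at most $D(q')$ on each component of $Q^{-1}(Y)$.
\end{lem}

\begin{proof}
Let $E$ be the set of critical values of $p$; it has fewer than $d$ points. We construct conformal disks $S_l$, univalent maps $\iota_l:U_l\to S_l$ and proper maps $Q_l:S_l\to S_{l+1}$ of degree at most $d$. They will satisfy $Q_l\circ\iota_l=\iota_{l+1}\circ f$, and the critical values of $Q_l$ will lie in $E_{l+1}=\iota_{l+1}(U_{l+1}\cap E)$.

Start with $S_n=U_n$ and $\iota_n=\mathrm{id}$. Given $\iota_{l+1}$, let $\tilde U$ be the component of $p^{-1}(U_{l+1})$ containing $\varphi(U_l)$. It is a disk, and $\iota_{l+1}\circ p$ is a branched covering of $\tilde U$ onto $\iota_{l+1}(U_{l+1})$. The inclusion
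$$\iota_{l+1}(U_{l+1})\setminus E_{l+1}\subset S_{l+1}\setminus E_{l+1}$$
induces an isomorphism of fundamental groups. So the covering extends to a holomorphic branched covering $Q_l:S_l\to S_{l+1}$, where $S_l\supset\tilde U$, with the same degree and the same branch points. By the Riemann--Hurwitz formula, $S_l$ is a disk. Put $\iota_l=\varphi|_{U_l}$.

Identify $S_0$ with $\D$, and let $\iota=\iota_0$ and $Q=Q_{n-1}\circ\dots\circ Q_0$. At most $dq$ of the $U_l$ meet $E$, which gives 1. The components of the preimage of $Y$ in $S_{l+1}$ are disks. One of them can contain a critical value of $Q_l$ only if $U_{l+1}\cap f^{-(n-l-1)}(Y)$ meets $E$. This gives 2.
\end{proof}

Bounds on widths will be converted into bounds on diameters as follows.

\begin{lem}\label{diam}
Let $J$ be an open arc of length at most $1/2$, let $U\subset N$ be a domain with $\theta(U)\subset J$, and let $E\subset U$ be a continuum with $\W(U,E)\leq M$. Then
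$$\diam E\leq C(M)\dist(E,F_{\Ss\setminus J}).$$
Moreover, $\dist(F_t,F_{\Ss\setminus J})\to0$ as $J$ shrinks to $t$.
\end{lem}

\begin{proof}
The paths joining $E$ to the continuum $E'=F_{\Ss\setminus J}$ have width at most $M$. Teichm\"uller's estimate then bounds $\min\{\diam E,\diam E'\}/\dist(E,E')$ in terms of $M$. Also $\diam E\leq\diam N$, while $\diam E'$ is bounded below because $\theta$ is uniformly continuous on $X$. This proves the inequality. The last assertion holds because the fibers over the endpoints of $J$ accumulate only on $F_t$.
\end{proof}

Fix the arcs $I^*=[\frac1{2m},1-\frac1{2m}]$ and $J^*=(\frac1{4m},1-\frac1{4m})$.

\begin{pro}\label{chain}
Let $J_0,\dots,J_n=J^*$, $n\geq1$, be arcs with overlap at most $q$, such that $\tau$ maps $J_l$ homeomorphically onto $J_{l+1}$. Let $I_l\subset J_l$ be the arc mapped onto $I^*$ by $\tau^{n-l}$. Then
$$\diam F_{I_0}\leq C(q)\dist(F_{I_0},F_{\Ss\setminus J_0}).$$
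\end{pro}

\begin{proof}
Fix a Jordan disk $U^*$ with $F_{I^*}\subset U^*\subset N$ and $\theta(U^*)\subset J^*$. Let $\delta>0$ be smaller than $\dist(X,\partial N)$ and $\dist(F_{I^*},\partial U^*)$. Put $U_n=U^*$, and let $U_l$ be the component of $N\cap f^{-1}(U_{l+1})$ containing $F_{I_l}$. By Lemma \ref{N}, $U_l$ is simply connected and $\theta(U_l)\subset J_l$. So the $U_l$ have overlap at most $q$.

Let $\gamma$ be a path in $U_0$ from $F_{I_0}$ to a point $z\in\partial U_0$. Then $f^l(z)\in\partial N$ for some $l<n$, or else $f^n(z)\in\partial U^*$. In both cases one of the paths $f^l\circ\gamma$, which runs in $U_l$, has length at least $\delta$. By \eqref{push} and Lemma \ref{complete},
$$\W(U_0,F_{I_0})\leq D(q)\sum_l\frac{\area U_l}{\delta^2}\leq\frac{qD(q)\area N}{\delta^2}.$$
Now apply Lemma \ref{diam}.
\end{proof}

\section{The boundary $\partial B$ is a Jordan curve}

We now show that each fiber $F_t$ is a point. There are three cases, according to the expansion $t=\sum_{k\geq1}x_km^{-k}$.

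\subsection{Eventually periodic angles}

\begin{pro}\label{per}
If $t$ is eventually periodic under $\tau$, then $F_t$ is a point.
\end{pro}

\begin{proof}
A continuum mapped to a point by an iterate of $f$ is a point, so we may assume that $t$ is periodic. Replace $f$ by an iterate, restricted to a simply connected neighborhood of $K$, and measure angles from $t$. This does not change the fibers, and reduces the proof to $t=0$.

The arcs $m^{-n}J^*$, $n\geq0$, have overlap at most $3$ and omit $0$. The continua $E_n=F_{m^{-n}I^*}$ accumulate only on $F_0$. By Proposition \ref{chain},
$$\diam E_n\leq C\dist(E_n,F_0)\to0 .$$
Also $E_n\cap E_{n+1}\neq\emptyset$ and $f(E_{n+1})\subset E_n$. Hence the accumulation set of the $E_n$ is connected and consists of fixed points. It is therefore a single point $z^+$. Thus $F_s\to z^+$ as $s\to0^+$. In the same way, $F_s$ tends to a point $z^-$ as $s\to0^-$.

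The bounded function $\Phi$ is the Poisson integral of its radial limits, and these tend to $z^+$ and $z^-$ on the two sides of $\zeta(0)$. If $z^+\neq z^-$, then $\Phi$ has different limits along different chords ending at $\zeta(0)$, contrary to Lindel\"of's theorem. So $z^+=z^-$, and $\Phi$ extends continuously to $\zeta(0)$. Hence $\Imp(0)$ is a point, and so is $F_0$.
\end{proof}

\subsection{Angles with unbounded gaps}

From now on $t$ is not eventually periodic. Put $t_i=\tau^i(t)$. For $i\leq j$, let $x[i,j]$ be the word $x_{i+1}\cdots x_j$, and let $C[i,j]\ni t_i$ be the open $m$-adic interval with these digits. Thus $C[j,j]=(0,1)$, and $\tau$ maps $C[i,j]$ homeomorphically onto $C[i+1,j]$ when $i<j$.

For $l<l'$, the intervals $C[l,j]$ and $C[l',j]$ meet only if $x[l',j]$ is a prefix of $x[l,j]$. Writing $|v|$ for the length of a word $v$, we obtain:

\medskip
$(\star)$ \emph{If $x[i,j]$ ends with $v$ and contains no other occurrence of $v$, then the intervals $C[l,j]$, $i\leq l\leq j-|v|$, are pairwise disjoint.}
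\medskip

A non-empty word is \emph{recurrent} if it occurs infinitely often in $x=x_1x_2\cdots$. Its \emph{gaps} are the differences between the positions of consecutive occurrences.

\begin{pro}\label{unb}
If some recurrent word $v$ has unbounded gaps, then $F_t$ is a point.
\end{pro}

\begin{proof}
The sequence $x$ contains arbitrarily long words $v'$ in which $v$ occurs only as a suffix. Let the first occurrence of such a word end at $j$. Apply $(\star)$ to $v'$ in $x[0,j]$, and to $v$ in $v'$. It follows that the intervals $C[l,j]$, $0\leq l\leq j$, have overlap at most $|v|+2$.

Let $n\geq j$ be the first index with $t_n\in I^*$, and let $J_l\ni t_l$, $0\leq l\leq n$, be the pullbacks of $J_n=J^*$. For $j\leq l\leq n$ we have $J_l=\pm m^{l-n}J^*$, with a fixed sign. These arcs omit $0$ and have overlap at most $3$. Consequently $J_l\subset C[l,j]$ for $l\leq j$, and the whole sequence has overlap at most $|v|+5$.

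Proposition \ref{chain} gives $\diam F_t\leq C\dist(F_t,F_{\Ss\setminus J_0})$, with $C$ independent of $v'$. The right side tends to zero as $|v'|\to\infty$.
\end{proof}

\subsection{Angles with bounded gaps}

\begin{pro}\label{bdd}
If every recurrent word has bounded gaps, then $F_t$ is a point.
\end{pro}

We first construct a nest of words, then the puzzle pieces, and then bound the widths of the resulting annuli.

\begin{lem}\label{words}
There are recurrent words $w_1,w_2,\dots$ with the following properties.

1. The word $w_{n+1}$ ends with $w_n$, and contains another occurrence of $w_n$ disjoint from this suffix.

2. The positions of two different occurrences of $w_n$ differ by at least $|w_n|/3$.

3. If $x[0,j]$ ends with $w_{n+1}$, the intervals $C[l,j]$ with $j-|w_{n+1}|\leq l\leq j-|w_n|$ have overlap at most $3$.
\end{lem}

\begin{proof}
Let $v$ be recurrent, and let $g$ be the largest gap of $v$ that appears infinitely often. There is a recurrent word $v'$ of length $|v|+g-1$ in which $v$ occurs only as a suffix. Every recurrent word of this length contains $v$. Two occurrences of $v'$ are at least $g$ apart, since otherwise the final $v$ of the earlier one would lie inside the later one.

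We claim that $g-1\geq|v|/2$. This is clear if $g>|v|$. Otherwise put $r=|v|-g+1$. In a tail of $x$, every word of length $r$ lies inside an occurrence of $v$, at one of $g$ possible places. By the Morse--Hedlund theorem, a sequence that is not eventually periodic contains at least $r+1$ different words of length $r$. So $g\geq r+1$, which is the claim. It follows that $|v'|\geq\frac32|v|$ and $g\geq|v'|/3$.

Start with any recurrent $v_0$, and put $v_{k+1}=v_k'$ and $w_n=v_{3n}$. Property 2 has just been proved, and 3 follows from three applications of $(\star)$. For 1, the prefix of $v_{k+3}$ of length $|v_{k+1}|$ contains $v_k$, and $|v_{k+3}|\geq\frac94|v_{k+1}|\geq|v_{k+1}|+|v_k|$.
\end{proof}

Let $j_n(i)$ be the least $j$ such that $x[i,j]$ contains $w_n$. By property 1,
\begin{equation}\label{between}
x[j_n(i),j_{n+1}(i)]\ \text{ contains }w_n .
\end{equation}

Some digit other than $0$ is recurrent, so the runs of $0$ in $x$ have bounded length. The same holds for the digit $m-1$. Hence all $t_i$ lie in a closed arc $I\subset(0,1)$. Choose a Jordan disk $V$ with analytic boundary such that $F_I\subset V\Subset N$ and $0\notin\theta(V)$. Choose a Riemann map $\psi:\D\to V$, and $r<1$ with $F_I\subset\psi(r\D)$.

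The puzzle depends on a large even integer $L$; \emph{all constants below are independent of $L$}. For $0\leq s\leq2L$ put
$$V_s=\psi\big(\{|z|<1-(1-r)s/(2L)\}\big).$$
These disks contain $F_I$, and there are constants $c,C>0$ such that
\begin{equation}\label{rings}
\dist(V_{s+1},\partial V_s)\geq c/L,\qquad\area(V_s\setminus V_{s+1})\leq C/L .
\end{equation}
Set
$$\sigma(i,j)=\sum_{n=1}^{L}\min\{2,\ \text{the number of occurrences of $w_n$ in }x[i,j]\}.$$
The \emph{puzzle pieces} are defined by downward induction on $i$. We put $P[j,j]=V_0$, and for $i<j$,
$$P[i,j]=\text{the component of }V_{\sigma(i,j)}\cap f^{-1}(P[i+1,j])\text{ containing }F_{t_i}.$$
They are Jordan disks. Indeed, the components of the $G$-preimage of a Jordan disk are Jordan disks, and so are the components of the intersection of two Jordan disks in $\C$. By induction, $\theta(P[i,j])\subset C[i,j]$, and $P[i,j]$ decreases as $j$ increases.

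Let $n\leq L$, $j=j_n(i)$ and $j'=j_{n+1}(i)$. For $i\leq l\leq j$, the word $w_n$ occurs at most once in $x[l,j]$. By \eqref{between}, it occurs at least once more in $x[l,j']$. Therefore
\begin{equation}\label{jump}
\sigma(l,j')\geq\sigma(l,j)+1\qquad(i\leq l\leq j).
\end{equation}
In particular $P[i,j']\Subset P[i,j]$, and we may define
$$a_n=\sup_{i\geq0}\W\big(P[i,j_n(i)],\,P[i,j_{n+1}(i)]\big),\qquad1\leq n\leq L.$$

\begin{lem}\label{bounds}
There is a constant $C_*$ such that $a_n\leq C_*L$ for $1\leq n\leq L$.
\end{lem}

\begin{proof}
Put $Z=8D(8)^2$. Fix $n$ and $i$, and let $j=j_n(i)$, $j'=j_{n+1}(i)$. Put $k=j-|w_{n-Z}|$ if $n>Z$, and $k=j$ otherwise. For $i\leq l\leq k$ write
$$U_l=P[l,j],\qquad A_l=P[l,j'],\qquad s_l=\sigma(l,j).$$
By $(\star)$ and Lemma \ref{words}(3), the $U_l$ have overlap at most $q=1+3Z+|w_1|$. By Lemma \ref{words}(1), $2(n-Z)-1\leq s_l\leq2n-1$. So $s_l$ takes at most $2Z+1$ values.

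Consider the paths in $U_i$ from $\overline{A_i}$ to a point $z\in\partial U_i$. Let $\Gamma_1$ consist of those for which $f^{l-i}(z)\in\partial V_{s_l}$ for some $l\in[i,k]$. Let $\Gamma_2$ consist of the others. By the definition of the pieces, paths in $\Gamma_2$ satisfy $f^{k-i}(z)\in\partial U_k$. If $n\leq Z$, then $U_k=V_{s_k}$, so $\Gamma_2$ is empty.

\textbf{Step 1.} \emph{$\W(\Gamma_1)\leq C_1L$.}

Take a path in $\Gamma_1$ and a corresponding index $l$. By \eqref{jump}, its image under $f^{l-i}$ runs in $U_l$ from $\overline{V_{s_l+1}}$ to $\partial V_{s_l}$. So this image has length at least $c/L$ inside $R_l=U_l\cap(V_{s_l}\setminus V_{s_l+1})$. The sets $R_l$ have overlap at most $q$, and they lie in at most $2Z+1$ of the rings in \eqref{rings}. By \eqref{push} and Lemma \ref{complete},
$$\W(\Gamma_1)\leq D(q)\frac{L^2}{c^2}\sum_l\area R_l\leq D(q)\frac{L^2}{c^2}\cdot q(2Z+1)\frac CL=C_1L .$$

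\textbf{Step 2.} \emph{If $n>Z$ and $M=\max\{a_1,\dots,a_{n-1}\}$, then $\W(\Gamma_2)\leq M/2+C_2$.}

Here $j=j_{n-Z}(k)$. Put
$$h=j_{n-1}(k),\qquad Y'=P[k,h],\qquad Y=P[k,j_n(k)].$$
By \eqref{between}, $j_n(k)\leq j'$, so $A_k\subset Y$. The definition of $M$ and the Gr\"otzsch inequality give
$$\W(Y',Y)\leq M,\qquad\W(U_k,Y)\leq M/Z .$$

We claim that the sets $U_l\cap f^{-(k-l)}(Y')$, $i\leq l\leq k$, have overlap at most $8$. They are mapped by $\theta$ into the intervals $C[l,h]\subset C[l,j]$. For $l\leq j-|w_{n-1}|$ these have overlap at most $4$, by $(\star)$ and Lemma \ref{words}(3). Now let $j-|w_{n-1}|\leq l<l'\leq k$, and suppose that $C[l,h]$ meets $C[l',h]$. Then $x[l',h]$, which ends with $w_{n-1}$, is a prefix of $x[l,h]$. So occurrences of $w_{n-1}$ end at $h$ and at $h-(l'-l)$, and Lemma \ref{words}(2) gives $l'-l\geq|w_{n-1}|/3$. Hence the overlap in this range is also at most $4$, and the claim follows.

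Apply Lemma \ref{complete} to $U_i,\dots,U_k$. Let $\hat A\subset\hat A'$ be the components of $Q^{-1}(Y)$ and $Q^{-1}(Y')$ containing $\iota(A_i)$. The degree of $Q$ is at most $D(q)$, and its degree on $\hat A'$ is at most $D(8)$. The map $\iota$ sends each path of $\Gamma_2$ to a path that starts in the closure of $\hat A$ and leaves every compact subset of $\D$. By Theorem \ref{KL},
$$\W(\Gamma_2)\leq\W(\D,\hat A)\leq\max\{C_2,\ M/2,\ 4D(8)^2M/Z\}\leq M/2+C_2 .$$

The two steps give $a_n\leq C_1L$ for $n\leq Z$, and $a_n\leq\frac12\max\{a_1,\dots,a_{n-1}\}+(C_1+C_2)L$ for $n>Z$. By induction, the lemma holds with $C_*=2(C_1+C_2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bdd}]
Let $j=j_{L/2+1}(0)$. Inside $P[0,j]$, the fiber $F_t$ is surrounded by $L/2$ nested annuli, each of width at most $C_*L$. So $\W(P[0,j],F_t)\leq2C_*$. By Lemma \ref{diam},
$$\diam F_t\leq C\dist(F_t,F_{\Ss\setminus C[0,j]}),$$
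with $C$ independent of $L$. As $L\to\infty$, the interval $C[0,j]$ shrinks to $t$, and the right side tends to zero.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{C}]
By Propositions \ref{per}, \ref{unb} and \ref{bdd}, every fiber is a point. So $\theta:\partial B\to\Ss$ is a continuous bijection, hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For 1, apply Theorem \ref{C} to an iterate, with $\Omega=\C$.

For 2, suppose that a component of $\overline\C\setminus\overline B$ contains a point and all its preimages. Move this point to $\infty$. The complement of the component is then a full continuum in $\C$ that contains $\overline B$ and no pole. It has a simply connected neighborhood $\Omega$ without poles, and Theorem \ref{C} applies. Conversely, if $B$ is a Jordan domain, then $\overline\C\setminus\overline B$ is connected and contains its own preimage.
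\end{proof}

\section{McMullen Maps}

We now verify the criterion of Theorem \ref{D} for McMullen maps. Assume that $J(f_\lambda)$ is not a Cantor set, and put $\nu=m+\ell$.

By the Escape Trichotomy \cite{DLU}, the Julia set is a Cantor set as soon as $B_\lambda$ contains one of the free critical points, which are the solutions of $z^\nu=\ell\lambda/m$. So all critical points in $B_\lambda$ are poles. The successive pullbacks around $\infty$ of a small disk about $\infty$ are then disks containing only one pole. They exhaust $B_\lambda$, so $0\notin B_\lambda$.

If $\omega^\nu=1$, then $f_\lambda(\omega z)=\omega^mf_\lambda(z)$ and $\omega B_\lambda=B_\lambda$. The map $\pi(z)=z^\nu/\lambda$ semiconjugates $f_\lambda$ to
$$g(u)=a\,\frac{(1+u)^\nu}{u^\ell},\qquad a=\lambda^{m-1}.$$
Let $B$ be the immediate basin of $\infty$ for $g$, so that $B_\lambda=\pi^{-1}(B)$. We have $g^{-1}(0)=\{-1\}$ and $g(0)=\infty$. Thus $0$ and $-1$ lie in the Fatou set of $g$, outside $\overline B$.

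\begin{pro}\label{same}
The points $0$ and $-1$ lie in the same component of $\overline\C\setminus\overline B$.
\end{pro}

The paths $\gamma_n$ in the proof are modeled on Devaney's Cantor necklaces \cite{D} and on the cut rays of \cite{QWY}. We do not need them to converge.

\begin{proof}
\textbf{Step 1.} \emph{Three inverse branches.} On the upper half-plane $\Hh$ consider
$$\Lambda(u)=\nu\log(1+u)-\ell\log u,\qquad\Lambda'(u)=\frac{mu-\ell}{u(1+u)} .$$
This Schwarz--Christoffel map sends $\Hh$ conformally onto the strip $\{-\ell\pi<\operatorname{Im}\xi<m\pi\}$ slit along the real half-line $[\Lambda(\ell/m),+\infty)$.

Its inverse, taken above the real axis, extends continuously to a map $\Xi_+$ on $\{0\leq\operatorname{Im}\xi\leq m\pi\}$. Taken below the real axis, it extends continuously and by reflection to a bounded map $\Xi_-$ on $\Sigma=\{-2\ell\pi\leq\operatorname{Im}\xi\leq0\}$, holomorphic in the interior. Both maps tend to $-1$ as $\operatorname{Re}\xi\to-\infty$. As $\operatorname{Re}\xi\to+\infty$, we have $\Xi_+\to\infty$ and $\Xi_-\to0$. Moreover, $g(\Xi_\pm(\xi))=ae^\xi$.

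After complex conjugation if necessary, $a=|a|e^{-i\vartheta}$ with $0\leq\vartheta\leq\pi$. For $u\in\overline\Hh\setminus\{0,\infty\}$ put $\xi(u)=\log(u/|a|)+i\vartheta$, so that $\operatorname{Im}\xi(u)\in[\vartheta,\vartheta+\pi]\subset[0,2\pi]$. Since $m,\ell\geq2$, the formulas
$$h_0=\Xi_+(\xi),\qquad h_1=\Xi_-(\xi-2\pi i),\qquad h_2=\Xi_-(\xi-4\pi i)$$
define inverse branches of $g$, and $h_0,h_1$ take values in $\overline\Hh$. They extend continuously by $h_j(0)=-1$, $h_0(\infty)=\infty$ and $h_1(\infty)=h_2(\infty)=0$.

\textbf{Step 2.} \emph{Paths that enter the basin only once.} Let $B_0=\{|u|>R\}\cup\{\infty\}$ with $R$ large, and let $B_{n+1}$ be the component of $g^{-1}(B_n)$ containing $\infty$. These domains increase to $B$. We construct paths $\gamma_n$ in $\overline\Hh$ from $0$ to $\infty$, meeting these two points only at their ends, such that $\gamma_n^{-1}(B_n)$ is a terminal interval of the parameter.

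Let $\gamma_0$ be the positive imaginary axis. Given $\gamma_n$, the part of $h_j\circ\gamma_n$ lying in $g^{-1}(B_n)$ is connected and contains $h_j(\infty)$. For $j=0$ it therefore lies in $B_{n+1}$. For $j=1,2$ it lies in the component containing $0$, so
\begin{equation}\label{miss}
h_1\circ\gamma_n\ \text{ and }\ h_2\circ\gamma_n\ \text{ avoid }B_{n+1}.
\end{equation}
We may thus take for $\gamma_{n+1}$ the reverse of $h_1\circ\gamma_n$, followed by $h_0\circ\gamma_n$.

\textbf{Step 3.} \emph{A channel from $-1$ to $0$.} The curves $\xi\circ\gamma_n-2\pi i$ and $\xi\circ\gamma_n-4\pi i$ join the two ends of $\Sigma$. They lie on opposite sides of the strip
$$S=\{\vartheta-3\pi<\operatorname{Im}\xi<\vartheta-2\pi\}.$$
Let $S_n\subset\Sigma$ be the component of their complement that contains $S$. Then $\Xi_-(S_n)$ is a bounded open set whose boundary lies on the two paths in \eqref{miss}. Since $B_{n+1}$ is connected and unbounded, it is disjoint from $\Xi_-(S_n)$.

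This holds for every $n$, so the connected open set $\Xi_-(S)$ is disjoint from $\overline B$. Its closure contains $0$ and $-1$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{same} and Theorem \ref{D}, $\partial B$ is a Jordan curve. It separates $0$ from $\infty$, so $\partial B_\lambda=\pi^{-1}(\partial B)$ is a Jordan curve too.
\end{proof}

\section{Higher Regularity of the Boundary}

The necessity in Theorem \ref{B} holds in general. It is analogous to the theorem of Carleson, Jones and Yoccoz \cite{CJY} that a polynomial whose basin of infinity is a John domain is semi-hyperbolic.

\begin{pro}\label{nec}
In the setting of Theorem \ref{C}, suppose that $B$ is attracting and $\partial B$ is a quasi-circle. Then $\partial B$ contains no parabolic periodic point and no recurrent critical point.
\end{pro}

\begin{proof}
The attracting petals at a parabolic point avoid $B$, and their union has Lebesgue density one at that point. A quasi-disk has positive lower density at each boundary point. So $\partial B$ contains no parabolic point.

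Let $\mathcal C\subset\Ss$ be the set of angles of the critical points on $\partial B$. We may assume $\mathcal C\neq\emptyset$. The map $\zeta$ conjugates two expanding analytic circle maps, so it is quasisymmetric. Hence so is $\gamma=\Phi\circ\zeta:\Ss\to\partial B$. For an arc $I$, write $\|I\|=\diam\gamma(I)$. There are constants $C,\alpha>0$ such that
$$C^{-1}(|I'|/|I|)^\alpha\leq\|I'\|/\|I\|\leq C(|I'|/|I|)^{1/\alpha}\qquad\text{for }I\subset I' .$$
In this proof, $r\cdot I$ denotes the arc concentric with $I$ and $r$ times as long, or $\Ss$ if $r|I|\geq1$.

Put $\kappa(I)=\log(\|\tau(I)\|/\|I\|)$. Since $f$ is locally a power map in conformal coordinates, $\kappa(I)=\log\max_{\gamma(I)}|f'|+O(1)$. For $I\subset I'$, the difference $\kappa(I')-\kappa(I)$ is therefore at least
\begin{itemize}
\item[(i)] $-C$ in all cases;
\item[(ii)] $\log(\|I'\|/\|I\|)-C$ if $I$ meets $\mathcal C$.
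\end{itemize}
It is also at least
\begin{itemize}
\item[(iii)] $-Cm^{-\alpha i}$ if $m^i\cdot I'$ misses $\mathcal C$, where $i\geq0$.
\end{itemize}
For bounded $i$, (iii) follows from (i). For large $i$, quasisymmetry shows that $\|I'\|$ is $O(m^{-\alpha i})$ times the distance from $\gamma(I')$ to $\gamma(\mathcal C)$. So $f'$ varies by a factor $1+O(m^{-\alpha i})$ on the convex hull of $\gamma(I')$, which gives (iii).

Fix a large integer $s$; the constants below do not depend on it. Consider successive pullbacks $I_1,\dots,I_n$ under $\tau$ of an open arc $I_0$ of length $m^{-s-1}$. Let $\mu_n$ be the largest possible number of these pullbacks that meet $\mathcal C$, over all choices of $I_0$ and of the branches. It is non-decreasing in $n$. Take a sequence that attains $\mu_n$, and put $I'_l=m^s\cdot I_l$. The following sum telescopes:
\begin{equation}\label{tele}
\sum_{l=1}^n\big(\kappa(I'_l)-\kappa(I_l)\big)=\log\frac{\|I'_0\|}{\|I_0\|}-\log\frac{\|I'_n\|}{\|I_n\|}\leq Cs .
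\end{equation}

For each $i\geq0$, the arcs $m^i\cdot I'_l$ with $l>s+i$ are again successive pullbacks of an arc of length $m^{-s-1}$. So at most $\mu_n+s+i$ of the arcs $m^i\cdot I'_l$, $1\leq l\leq n$, meet $\mathcal C$.

Apply (ii) to the $\mu_n$ indices $l$ for which $I_l$ meets $\mathcal C$. Group the other indices by the least $i$ for which $m^i\cdot I'_l$ meets $\mathcal C$, and apply (i) or (iii). The sum in \eqref{tele} is then at least
$$\mu_n(\alpha s\log m-C)-C\sum_{i\geq0}m^{-\alpha i}(\mu_n+s+i)\geq\mu_n(\alpha s\log m-C')-C's .$$
If $s$ is large enough, it follows that $\mu_n$ is bounded independently of $n$.

Suppose now that $c\in\mathcal C$ is recurrent. The orbit of $c$ returns to every open arc containing $c$, so every such arc has a pullback that again contains $c$. Repeating this gives $\mu_n\to\infty$, a contradiction.
\end{proof}

For the converse we use three known results. Following \cite{QWY}, a rational map $f$ satisfies the \textbf{BD} condition on $\partial B$ if each point of $\partial B$ is the center of a disk whose pullbacks meeting $\partial B$ are simply connected and have degree bounded by one constant.

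\begin{itemize}
\item[(a)] If an attracting immediate basin of a rational map is a Jordan domain, and the \textbf{BD} condition holds on its boundary, then this boundary is a quasi-circle \cite[Section 6]{QWY}.
\item[(b)] A $C^2$ covering of the circle, of degree at least two and without critical points, is expanding if all its periodic points are hyperbolic and repelling \cite{Ma1}.
\item[(c)] Suppose that a point in the Julia set of a rational map is neither parabolic periodic nor in the $\omega$-limit set of a recurrent critical point. Then it has neighborhoods all of whose pullbacks are as small as we please and have bounded degree \cite{Ma2}.
\end{itemize}

The idea of applying (b) to an external map appears in \cite{BOPT}.

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, $\overline{B_\lambda}$ is an invariant closed Jordan disk omitting $0$. In the coordinate $1/z$ we are thus in the setting of Theorem \ref{C}, and Proposition \ref{nec} gives the necessity. For the sufficiency it is enough, by (a), to verify the \textbf{BD} condition.

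\textbf{Case 1: $\partial B_\lambda$ contains a critical point.} By symmetry it contains all the free critical points, so none of them is recurrent. Hence (c) applies at every point of $\partial B_\lambda$. Sufficiently small pullbacks contain at most one critical value each, so the pullbacks of a small disk are simply connected. By compactness of $\partial B_\lambda$, the \textbf{BD} condition holds.

\textbf{Case 2: $\partial B_\lambda$ contains no critical point.} The restriction $f_\lambda:\overline{B_\lambda}\to\overline{B_\lambda}$ is an open map, and $f_\lambda$ is locally injective along $\partial B_\lambda$. So points just outside $\overline{B_\lambda}$ are mapped outside $\overline{B_\lambda}$. Conjugate $f_\lambda$ by a Riemann map of $\overline\C\setminus\overline{B_\lambda}$ and reflect. The result is an analytic covering $h$ of the unit circle, of degree $m$ and without critical points.

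Periodic points on $\partial B_\lambda$ are landing points of periodic rays, so they are repelling or parabolic, and the latter is excluded. Suppose a periodic point of $h$ on the circle were not repelling. Its multiplier is positive, so it would be attracting or parabolic, and it would attract orbits off the circle. An orbit of $f_\lambda$ would then converge to a repelling cycle without landing on it, which is impossible.

So $h$ is expanding, by (b). On the other side of the curve, $f_\lambda$ is conjugate to $z^m$. Hence the pullbacks along $\partial B_\lambda$ of a sufficiently small disk remain in a neighborhood of $\partial B_\lambda$ that contains no critical point. They are therefore univalent, and the \textbf{BD} condition holds.
\end{proof}

\begin{thebibliography}{BOPT}

\bibitem[ARS]{ARS} M. Alhamed, L. Rempe and D. Sixsmith, \emph{Geometrically finite transcendental entire functions}, arXiv:2003.08884.

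\bibitem[BFR]{BFR} W. Bergweiler, N. Fagella and L. Rempe-Gillen, \emph{Hyperbolic entire functions with bounded Fatou components}, Comment. Math. Helv. 90 (2015).

\bibitem[BOPT]{BOPT} A. Blokh, L. Oversteegen, R. Ptacek and V. Timorin, \emph{Quadratic-like dynamics of cubic polynomials}, Comm. Math. Phys. 341 (2016).

\bibitem[CJY]{CJY} L. Carleson, P. Jones and J.-C. Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994).

\bibitem[Ch]{Ch} A. Ch\'eritat, \emph{Relatively compact Siegel disks with non-locally connected boundaries}, Math. Ann. 349 (2011).

\bibitem[D]{D} R. Devaney, \emph{Cantor necklaces and structurally unstable Sierpinski curve Julia sets for rational maps}, Qual. Theory Dyn. Syst. 5 (2004).

\bibitem[DLU]{DLU} R. Devaney, D. Look and D. Uminsky, \emph{The escape trichotomy for singularly perturbed rational maps}, Indiana Univ. Math. J. 54 (2005).

\bibitem[GYZ]{GYZ} Y. Gao, L. Yang and J. Zeng, \emph{Rigidity of McMullen Julia sets}, arXiv:2606.24520.

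\bibitem[KL]{KL} J. Kahn and M. Lyubich, \emph{The Quasi-Additivity Law in conformal geometry}, Ann. of Math. 169 (2009); arXiv:math/0505191.

\bibitem[KSS]{KSS} O. Kozlovski, W. Shen and S. van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. 165 (2007).

\bibitem[KS]{KS} O. Kozlovski and S. van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. Lond. Math. Soc. 99 (2009).

\bibitem[L]{L} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[Ma1]{Ma1} R. Ma\~n\'e, \emph{Hyperbolicity, sinks and measure in one-dimensional dynamics}, Comm. Math. Phys. 100 (1985).

\bibitem[Ma2]{Ma2} R. Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton University Press, 2006.

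\bibitem[Mo]{Mo} S. Morosawa, \emph{Julia sets of subhyperbolic rational functions}, Complex Variables Theory Appl. 41 (2000).

\bibitem[Pi]{Pi} K. Pilgrim, \emph{Rational maps whose Fatou components are Jordan domains}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[Po]{Po} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem[Pr]{Pr} F. Przytycki, \emph{Accessibility of typical points for invariant measures of positive Lyapunov exponents for iterations of holomorphic maps}, Fund. Math. 144 (1994).

\bibitem[QW]{QW} W. Qiu and L. Wang, \emph{Bounded Fatou components of cosine functions}, arXiv:2511.20010.

\bibitem[QWY]{QWY} W. Qiu, X. Wang and Y. Yin, \emph{Dynamics of McMullen maps}, Adv. Math. 229 (2012), 2525--2577.

\bibitem[QY]{QY} W. Qiu and Y. Yin, \emph{Proof of the Branner--Hubbard conjecture on Cantor Julia sets}, Sci. China Ser. A 52 (2009).

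\bibitem[Ri]{Ri} T. Richards, \emph{Conformal equivalence of analytic functions on compact sets}, arXiv:1505.02671.

\bibitem[R]{R} P. Roesch, \emph{On local connectivity for the Julia set of rational maps: Newton's famous example}, Ann. of Math. 168 (2008).

\bibitem[RY]{RY} P. Roesch and Y. Yin, \emph{Bounded critical Fatou components are Jordan domains for polynomials}, Sci. China Math. 65 (2022).

\bibitem[WYZ]{WYZ} X. Wang, Y. Yin and J. Zeng, \emph{Dynamics of Newton maps}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[Z]{Z} J. Zeng, \emph{Wandering exposed Julia components of rational maps}, arXiv:2610.31055.

\end{thebibliography}

\end{document}
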